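# The low temperature XY model on an arbitrary planar map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the XY model on a planar map with faces of bounded degree. We assume no periodicity, no statistical homogeneity and no bound on the vertex degrees. We prove that the two-point function is $\exp(-(1+o(1))R/2\beta)$ as $\beta\to\infty$, where $R$ is the effective resistance, uniformly in the map and in the two points. It follows that a one-ended map of this kind is magnetized at low temperature exactly when it is transient. We also show that the integer-valued Gaussian field delocalizes at high temperature on every recurrent one-ended planar graph of bounded degree. The proof is a renormalization procedure that erases isolated defects and clusters nearby ones.

## 1. Introduction

Fröhlich and Spencer [FS] proved that the XY model on $\mathbb Z^2$ has a Berezinskii–Kosterlitz–Thouless (BKT) phase, in which spin waves govern the decay of correlations. This work asks whether planarity alone is enough for such a phase. We show that it is, as soon as the faces have bounded degree, and with a temperature threshold that depends only on this bound.

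Our method comes from the work of Bolthausen, Caravenna and de Tilière [BCT] on a diluted polymer model. They remove a sparse random set of charges scale by scale, erasing those that are isolated and clustering those that are close, and every step gives an inequality in the same direction. We apply this scheme to the faces that are allowed to carry a vortex.

### 1.1. The model and the two-point function

A *map* is a finite connected graph $G$ embedded in the sphere. Loops and multiple edges are allowed, and the degree of a face counts its edges with multiplicity. The XY model at inverse temperature $\beta$ is the probability measure on angles $(\theta_v)$ with density proportional to
$$\exp\Big(\beta\sum_{vv'\in E(G)}\cos(\theta_v-\theta_{v'})\Big).$$
We write $\langle\cdot\rangle_{G,\beta}$ for its expectation, and $R_G(u,v)$ for the effective resistance when every edge has resistance one.

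An upper bound on correlations holds on every graph, by the argument of McBryan and Spencer [MS].

**Lemma 1.** *For $\beta\ge1$,*
$$\langle\cos(\theta_u-\theta_v)\rangle_{G,\beta}\le\exp\Big(-(1-\beta^{-2})\frac{R_G(u,v)}{2\beta}\Big).$$

*Proof.* For any real function $a$ on the vertices, the contour shift $\theta\mapsto\theta+ia$ bounds the left side by $\exp\big(a_v-a_u+\beta\sum_e(\cosh\nabla_ea-1)\big)$. Let $\beta a$ be the potential of the unit current from $u$ to $v$. Then $a_u-a_v=R_G/\beta$, $\sum_e(\nabla_ea)^2=R_G/\beta^2$ and $|\nabla_ea|\le1/\beta$. Now use $\cosh t-1\le(t^2+t^4)/2$ for $|t|\le1$. ∎

### 1.2. The main result

On planar maps this bound is asymptotically exact.

**Theorem 2.** *For every $\Delta$ and $\varepsilon>0$ there is $\beta_0(\Delta,\varepsilon)$ with the following property. If $\beta\ge\beta_0$ and $G$ is a map whose faces have degree at most $\Delta$, then for all vertices $u,v$,*
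$$\langle\cos(\theta_u-\theta_v)\rangle_{G,\beta}\ge\exp\Big(-(1+\varepsilon)\frac{R_G(u,v)}{2\beta}\Big).$$

Consider now an infinite, locally finite, one-ended plane graph $G$ with faces of degree at most $\Delta$. Exhaust it by finite connected sets $V_n$ with connected complements, and fix the angles outside $V_n$ to zero. By Ginibre's inequality [Gi], the two-point function and the magnetization have limits, which we denote by $\langle\cdot\rangle^{\rm w}$. Contracting the complement of $V_n$ gives a map with faces of degree at most $\Delta$. Lemma 1 and Theorem 2 therefore give the following, where $R^{\rm w}$ is the wired resistance.

**Corollary 3.** *As $\beta\to\infty$, with errors that depend only on $\Delta$ and $\beta$,*
$$\langle\cos(\theta_u-\theta_v)\rangle^{\rm w}=e^{-(1+o(1))R^{\rm w}(u,v)/2\beta},\qquad\langle\cos\theta_u\rangle^{\rm w}=e^{-(1+o(1))R(u,\infty)/2\beta}.$$
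*In particular, for $\beta\ge\beta_0(\Delta)$ the magnetization is positive if and only if $G$ is transient.*

The corollary holds, with one universal threshold, for every realization of the Poisson–Delaunay triangulation and of the uniform infinite planar triangulation. The latter is one-ended [AS] and recurrent [GN].

We now compare with earlier work. On the square lattice, the spin-wave exponent was obtained to leading order in [FS], and far more precise results are now known [BPR, PW]. Lammers [La], van Engelenburg and Lis [EL], and Aizenman, Harel, Peled and Shapiro [AHPS] established delocalization and the BKT phase on periodic planar graphs.

The closest results without periodicity are due to Dario and Garban [DG], who also explain why the previous proofs resist inhomogeneity. They treat supercritical percolation clusters and the Poisson–Voronoi graph by comparison with a periodic model, and obtain power-law lower bounds after averaging over the environment. See [DEG] for the Villain model and for height functions. These arguments use the law of the environment, whereas Theorem 2 concerns each fixed map.

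That recurrence forbids magnetization is classical [Ca, MW]. The converse fails for trees [PS]. To our knowledge it was not known for planar triangulations.

### 1.3. Beyond the XY model

Let $H$ be a finite connected planar graph with a root $o$. The *integer-valued Gaussian field* is the law on functions $\phi:V(H)\to\mathbb Z$ with $\phi(o)=0$ and weight $\exp\big(-\frac1{2\beta}\sum_e(\nabla_e\phi)^2\big)$. Large $\beta$ is now high temperature.

**Theorem 4.** *For every $\Delta$ and $\varepsilon>0$ there is $\beta_0(\Delta,\varepsilon)$ such that, if $\beta\ge\beta_0$ and all vertices other than $o$ have degree at most $\Delta$, then for every $x$,*
$$(1-\varepsilon)\,\beta R_H(x,o)\le\operatorname{Var}\phi(x)\le\beta R_H(x,o).$$

The degree of $o$ is unrestricted, so $o$ may be a wired boundary. Hence, on a one-ended planar graph of bounded degree and for large $\beta$, the variance with zero boundary conditions outside $V_n$ diverges if and only if the graph is recurrent.

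### 1.4. On the hypotheses

The bound on the faces cannot be dropped from Theorem 2. For opposite points of a cycle of length $2n$, the resistance is $n/2$, while the two-point function is asymptotic to $2(I_1(\beta)/I_0(\beta))^n$ as $n\to\infty$. For large $\beta$, this decay rate is about twice the spin-wave rate.

Our results do not locate the transition. They also do not cover percolation clusters, whose faces are unbounded.

## 2. Strategy of the proof: a renormalization procedure

### 2.1. Some basic notation

A *system* is a triple $(\Gamma,Q,\sigma)$. Here $\Gamma$ is a closed subgroup of a finite-dimensional Euclidean space, $Q$ is a non-negative quadratic form, and $\sigma$ is a linear form that is integer-valued on $\Gamma$. For positive definite $Q$ we set
$$f(\Gamma,Q)=\frac{\int_{\Gamma\cap\{\sigma=1\}}e^{-Q/2}}{\int_{\Gamma\cap\{\sigma=0\}}e^{-Q/2}},$$
with integrals taken against the Haar measure of $\Gamma$. For degenerate $Q$, we define $f$ as the limit of $f(\Gamma,Q+t|\cdot|^2)$ as $t\downarrow0$. This limit is monotone, by the first of the next two lemmas. Both are proved in §4.2.

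**Lemma 5** (restriction). *Let $(\Gamma,Q,\sigma)$ and $(\Gamma',Q',\sigma')$ be systems. If a linear map $T$ satisfies $T\Gamma'\subset\Gamma$, $\sigma\circ T=\sigma'$ and $Q\circ T\le Q'$, then $f(\Gamma,Q)\ge f(\Gamma',Q')$.*

We stress that $T$ need not be injective.

**Lemma 6** (thinning). *Let $(\Gamma,Q,\sigma)$ be a system and $\lambda$ a linear form. If $0<a\le1$ and $e^{-1/a}\le p\le1$, then*
$$f\big(\Gamma\times\mathbb Z,\;Q(x)+a(m-\lambda(x))^2\big)\ge(1-p)\,f(\Gamma,Q)+p\,f\big(\Gamma\cap\{\lambda\in\mathbb Z\},Q\big).$$

In words, a weakly coupled integer variable may be erased, except with a small probability, in which case it leaves an integrality constraint behind. Both lemmas derive from an inequality of Regev and Stephens-Davidowitz [RS]. Its use for integer-valued fields goes back to [AHPS].

### 2.2. A preliminary transformation

An abstract graph has no length scales, so we first draw it on the flat cylinder $X=\mathbb R\times(\mathbb R/\mathbb Z)$, with distance $d$.

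Let $\Lambda\ge10$. A finite graph $H$ with degrees at most $\Delta$ is *$\Lambda$-packed* if:

- its vertices are points of $X$, which are the centres of disjoint embedded open discs of radii $\rho_x$;
- each edge $e=xy$ is a curve of length $|e|\le\Lambda\min(\rho_x,\rho_y)$.

We put $\mathcal A=\sum_x\rho_x^2$. Disjointness gives $\rho_y\le d(x,y)$ for $x\ne y$, so neighbours satisfy $\rho_y\le\Lambda\rho_x$. It also gives, for every point $z$ and every $t>0$,
$$\sum_{x:\ d(x,z)\le t,\ \rho_x\le t}\rho_x^2\le4t^2.\tag{2.1}$$

A *configuration* is a pair $(\sigma,\phi)\in\mathbb Z\times\mathbb R^{V(H)}$. We use two settings. Each comes with a scale $b$ and a test configuration $(1,g)$.

* **Twisted.** The height $\phi$ is multivalued and gains $\sigma$ at each turn around $X$. Thus, along a curve $e$ from $x$ to $y$, the increment $\nabla_e\phi$ is $\phi(y)-\phi(x)$ plus $\sigma$ times the signed number of crossings of $\mathbb R\times\{0\}$. We take $b=1$, and $g$ is the angular coordinate.
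* **Anchored.** Increments are ordinary differences. There are two sets of *terminal* vertices $T_0,T_1$, and we require $\phi=0$ on $T_0$ and $\phi=\sigma$ on $T_1$. The function $g$ is any $b^{-1}$-Lipschitz function on $X$ that equals $i$ within distance $b$ of $T_i$, for $i=0,1$.

In both settings $|\nabla_eg|\le|e|/b$ for every curve $e$ between vertices.

Write $\mathcal E(\phi)=\sum_{e\in E(H)}(\nabla_e\phi)^2$. For a set $F$ of edges, let $\mathcal S(F)$ be the system of *integer* configurations with $\nabla_e\phi=0$ on $F$, with quadratic form $r\mathcal E$. The core of the paper is the following estimate.

**Proposition 7.** *Given $\Delta,\Lambda$ and $\varepsilon\in(0,1)$, there are $C,r_0>0$ such that the following holds in both settings, for every $\Lambda$-packed graph and every $r\le r_0$. If the edges belong to $F$ independently, each with probability at most $r^3$, then*
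$$\mathbb E f(\mathcal S(F))\ge\exp\Big(-\frac{(1+\varepsilon)r}2\,\mathcal E(g)-Cr^2\frac{\mathcal A}{b^2}\Big).$$

Planarity enters only through the next lemma, proved in §5.2. It is a continuous analogue of the square tilings used in [BS]. The advantage of the continuum is that Koebe's theorems force neighbouring vertices to have comparable sizes.

**Lemma 8.** *Given $\Delta$ and $\varepsilon>0$, there are $\Lambda$ and $C$ with the following properties.*

*(a) Let $G$ be as in Theorem 2, let $u\neq v$, and put $R=R_G(u,v)$. The dual graph $H$ has a $\Lambda$-packing in which the boundaries of the faces $u$ and $v$ wind once around $X$, in opposite directions, and all other face boundaries have winding zero. In the twisted setting, $\mathcal E(g)\le(1+\varepsilon)R$ and $\mathcal A\le R$.*

*(b) Let $H$ be as in Theorem 4, without loops, let $x\ne o$, and put $R=R_H(x,o)$. Split $o$ and $x$ into sets $T_0$ and $T_1$ of leaves, one for each incident edge. The resulting graph has a $\Lambda$-packing, and there are $b,g$ as in the anchored setting, with $\mathcal E(g)\le(1+\varepsilon)/R$ and $\mathcal A/b^2\le C/R$.*

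### 2.3. The renormalization procedure

Lemma 6 first lets us replace integer heights by real ones, apart from constraints at a sparse random set of vertices. These constraints play the role of the charges in [BCT]. We remove them level by level.

*Renormalizing the environment (Section 3).* We mark the cells of a hierarchical grid that may still contain constraints. A mark passes to the next level if its surroundings are crowded, or if a biased coin shows heads. We show that the expected total area of the marks, over all levels, is a small fraction of $\mathcal A$.

*Renormalizing the partition function (Section 4).* Around an isolated group of marks, we cluster all the constraints into one integer variable and then erase this variable by Lemma 6. The price is extra stiffness, proportional to the area of the mark. The integer variable is weakly coupled because, in two dimensions, a bump function has bounded energy at every scale. This is also the source of the self-energy in [FS].

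*Completing the proof (Section 5).* Once no marks remain, we evaluate the energy of $g$.

## 3. Renormalization of the environment

In Sections 3 and 4, the constants $C$ depend only on $\Delta$ and $\Lambda$. We set
$$D=4\Lambda,\qquad B=200\Lambda^2,\qquad N=\lceil10B\rceil,\qquad\ell_k=bN^k,\qquad p=r^2.$$

The *level* of a vertex $x$ is the integer $k$ with $\ell_{k-1}<\rho_x\le\ell_k$. For $k\le0$, the *cells* of level $k$ are the non-empty intersections of $\mathbb R\times[0,1)$ with the half-open squares of the grid $\ell_k\mathbb Z^2$. We view them as subsets of $X$. For such a cell $P$ we write $\ell(P)=\ell_k$. Its diameter is at most $2\ell_k$. It is *occupied* if it contains a vertex with $\rho_x\le\Lambda\ell_k$.

Suppose that each vertex is a *seed* with probability at most $p$, and that each cell has a coin showing heads with probability $p$, all independently. We define marks recursively.

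A cell $P$ of level $k$ is **marked** if it is occupied and at least one of the following holds:

1. it is within distance $2\Lambda\ell_k$ of a seed of level $k$;
2. it contains a marked cell of level $k-1$ that is not quiet or whose coin shows heads.

A cell $P$ of level $k$ is **quiet** if
$$\sum_{\substack{S\text{ marked, of level}\,\le k\\2D\ell_k<d(S,P)\le B\ell_k}}\ell(S)^2\le\frac{\ell_k^2}{30}.\tag{3.1}$$

The recursion starts with no marks below the lowest level of a vertex. Note that (3.1) excludes any marked cell of level $k$ from the stated range of distances.

**Lemma 9.** *The marks are increasing functions of the seeds and coins. If $p$ is small enough, depending only on $\Lambda$, then*
$$\mathbb P(P\text{ marked})\le Cp\quad\text{for every }P,\qquad\qquad\mathbb E\sum_{P\text{ marked}}\ell(P)^2\le Cp\,\mathcal A.$$

*Proof.* Monotonicity is clear from the rules.

The mark of a cell $P$ of level $k$ depends only on the seeds, and on the coins of lower levels, within distance $D\ell_k$ of $P$. This follows by induction, because $(B+D+2)\ell_{k-1}\le\ell_k$. Hence the mark of $P$ is independent of its own coin, and of the mark of each cell $S$ appearing in (3.1).

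Put $\mu(P)=\ell(P)^2\,\mathbb P(P\text{ marked})$. For $P$ of level $k$, put also
$$s(P)=p\,\ell_k^2\cdot\#\{x\text{ of level }k:\ d(x,P)\le2\Lambda\ell_k\}.$$
A vertex $x$ contributes at most $Cp\rho_x^2$ to the sum of all the $s(P)$.

We prove by induction on the level of $P$ that
$$\mathbb P(P\text{ is marked, and is not quiet or has heads})\le\frac{\mathbb P(P\text{ marked})}{2N^2}.\tag{3.2}$$
Suppose that this holds below level $k$. Then every cell $P$ of level at most $k$ satisfies
$$\mu(P)\le s(P)+\tfrac12\sum_{P'\text{ child of }P}\mu(P').$$
For a family $\mathcal F$ of such cells that is closed under taking children, summation gives
$$\sum_{P\in\mathcal F}\mu(P)\le2\sum_{P\in\mathcal F}s(P).\tag{3.3}$$

Fix $P$ of level $k$. Let $\mathcal F$ consist of the cells of level $k$ within distance $B\ell_k$ of $P$, together with their descendants. By (2.1) and (3.3),
$$\sum_{S\in\mathcal F}\mu(S)\le Cp\,\ell_k^2.\tag{3.4}$$
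By Markov's inequality and the independence noted above, the left side of (3.2) is at most
$$\mathbb P(P\text{ marked})\Big(p+30\,\ell_k^{-2}\sum_{S\in\mathcal F}\mu(S)\Big)\le Cp\;\mathbb P(P\text{ marked}).$$
This proves (3.2) at level $k$ when $p$ is small.

The first bound of the lemma follows from (3.4). The second is (3.3) applied to the family of all cells. ∎

## 4. Renormalization of the partition function

Assign each edge to one of its endpoints, and give each vertex an independent coin of parameter $p/2$. Declare a vertex to be a seed if its coin shows heads or if an edge of $F$ is assigned to it. For $r\le1/(2\Delta)$ these seeds satisfy the assumptions of Section 3.

Let $\Omega_0$ be the event that no cell of level $0$ is marked and that no seed has positive level. Put $r'=(1+\varepsilon)r$ and $K=512\,\Delta\Lambda^2D^2$.

**Proposition 10.** *If $r$ is small enough, depending only on $\Delta,\Lambda,\varepsilon$, then*
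$$\mathbb Ef(\mathcal S(F))\ge\mathbb E\Big[\mathbf 1_{\Omega_0}\exp\Big(-\frac{r'}2\Big(\mathcal E(g)+\frac{14K}{b^2}\sum_{P\text{ marked}}\ell(P)^2\Big)\Big)\Big].$$

### 4.1. Proof of Proposition 10

We work with systems of the following form, which we call *networks*. The variables are configurations $(\sigma,\psi)$ with $\psi$ real. In the anchored setting they obey the terminal conditions.

The quadratic form is $r'\sum_ew_e(\nabla_e\psi)^2$, where the sum runs over a finite family of *springs*. A spring is a curve $e$ between two vertices, with a weight $w_e\ge0$. Its *mass* is $w_e|e|^2$.

The constraints are called *knots*, and they are of two kinds:

- a *pin* at $x$ requires $\psi(x)\in\mathbb Z$;
- the *knot of a seed* $x$ requires $\psi(x)\in\mathbb Z$ and $\nabla_e\psi=0$ on all edges of $H$ at $x$. Its vertices are $x$ and the neighbours of $x$.

**Step 1: passing to real heights.** Fix $F$. Let $W$ be the set of vertices that are neither terminals nor endpoints of edges of $F$. Take a real configuration $(\sigma,\psi)$ that obeys the terminal conditions, is integer outside $W$, and has zero increments on $F$. Take also integers $(m_x)_{x\in W}$.

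Set $\phi=m$ on $W$ and $\phi=\psi$ elsewhere. Then $(\sigma,\phi)$ belongs to $\mathcal S(F)$, and
$$r\mathcal E(\phi)\le r'\mathcal E(\psi)+2\Delta(1+\varepsilon^{-1})\,r\sum_{x\in W}(m_x-\psi(x))^2.$$
Apply Lemma 5. Then apply Lemma 6 to each $m_x$ in turn, using the coin of $x$. This is allowed for small $r$, because the probability required by that lemma is exponentially small in $1/r$.

All the remaining constraints, apart from the terminal conditions, are implied by the knots of the seeds. By Lemma 5,
$$\mathbb Ef(\mathcal S(F))\ge\mathbb Ef(\mathcal N),$$
where $\mathcal N$ has the edges of $H$ as springs of weight one, and has the knots of all the seeds.

**Step 2: the induction hypothesis.** We construct networks $\mathcal N_k$ for $k\le0$, starting from $\mathcal N_k=\mathcal N$ at a negative level below that of every vertex. The network $\mathcal N_k$ is determined by the seeds and by the cell coins of levels below $k$. Each of its knots is of one of three types.

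* *Dormant:* it is the knot of a seed of level greater than $k$.
* *Active:* its diameter is at most $2\Lambda\ell_k$, and all its vertices lie in marked cells of level $k$.
* *Frozen:* it lies within distance $2B\ell_{k-1}$ of a single terminal.

By rule 1, the knot of a seed of level $k$ is active at level $k$.

The springs of $\mathcal N_k$ are the edges of $H$, together with springs added at certain marked cells $S$ of level below $k$. The springs added at $S$ lie within distance $B\ell(S)$ of $S$ and have total mass at most $14K\ell(S)^2$. Each added spring is either a copy of an older spring, or a geodesic of length at most $8D\ell(S)$.

**Step 3: choosing the centres.** Fix $k<0$ and write $\ell=\ell_k$. By (3.1), two quiet marked cells of level $k$ are at distance either at most $2D\ell$ or greater than $B\ell$. Choose, by a fixed rule, a maximal family of such cells at mutual distances greater than $B\ell$. We call them *centres*. Every quiet marked cell of level $k$ is within distance $2D\ell$ of a centre.

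In each centre $P$, choose a vertex $x$ with $\rho_x\le\Lambda\ell$. Let $\chi$ be the function on $X$ that equals $1$ within distance $4D\ell$ of $x$, equals $0$ beyond distance $8D\ell$, and is affine in the distance in between.

Say that an active knot *belongs to $P$* if one of its vertices lies in a level-$k$ cell within distance $2D\ell$ of $P$. By (3.1) and the bound on its diameter, all its vertices then lie in such cells, so $\chi=1$ on the knot. By (3.1) again, $\chi=0$ on every active knot that does not belong to $P$.

If $\chi(y)>0$ at a vertex $y$, then $\rho_y\le8D\ell$. So a spring with such an endpoint has length at most $8D\Lambda\ell$, and lies within distance $B\ell/3$ of $x$. In particular, different centres involve disjoint sets of springs.

We distinguish three cases.

(i) *The vertex $x$ is within distance $B\ell$ of a terminal.* We declare the knots belonging to $P$ frozen, and change nothing.

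(ii) *Case (i) fails, and $\chi>0$ at some vertex of a dormant knot.* We change nothing. The seed of that knot has radius at most $8D\Lambda\ell\le\ell_{k+1}$, so its level is $k+1$. It is within distance $B\ell\le\ell_{k+1}$ of every knot belonging to $P$. By rule 1, all vertices of these knots lie in marked cells of level $k+1$.

(iii) *Neither of the above holds.* Then $\chi$ vanishes on the terminals and on all knots that do not belong to $P$. We proceed to Step 4.

**Step 4: clustering and erasing.** Call a spring *strained* if $\chi$ takes different values at its endpoints. Let $\mathfrak m$ be the total mass of the strained springs. We claim that
$$\mathfrak m\le K\ell^2.\tag{4.1}$$

By (2.1), the edges of $H$ contribute at most $\Delta\Lambda^2\cdot4(8D\ell)^2=K\ell^2/2$.

Now consider a strained spring added at a lower-level cell $S$. It contains a point at distance between $4D\ell$ and $8D\ell$ from $x$, and it lies within $\ell/10$ of $S$. Hence $S$ is counted in (3.1). Such springs therefore contribute at most $14K\ell^2/30$. This proves (4.1).

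Take a configuration $(\sigma,\psi)$ that satisfies all the constraints except the knots belonging to $P$. Take also an integer $m$, and set
$$\phi=(1-\chi)\psi+\chi m.$$
In the twisted setting, we read this formula in a single-valued determination of the heights on the ball of radius $B\ell\le1/10$ about $x$. The configuration $(\sigma,\phi)$ satisfies *all* the constraints, since $\phi=m$ on the knots belonging to $P$.

On a spring that is not strained, $|\nabla_e\phi|\le|\nabla_e\psi|$. On a strained spring $e=yy'$ with $\chi(y)>\chi(y')$, we have
$$\phi(y)-\phi(y')=(1-\chi(y'))(\psi(y)-\psi(y'))+(\chi(y)-\chi(y'))(m-\psi(y)).$$
Therefore
$$(\nabla_e\phi)^2\le3(\nabla_e\psi)^2+3(\nabla_e\chi)^2(\psi(y)-\psi(x))^2+3(\nabla_e\chi)^2(m-\psi(x))^2.\tag{4.2}$$

To account for the first two terms, we add two springs for each strained $e$:

- a copy of $e$, of weight $2w_e$;
- a geodesic from $x$ to $y$, of weight $3w_e(\nabla_e\chi)^2$.

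We have $|\nabla_e\chi|\le|e|/(4D\ell)$ and $d(x,y)\le8D\ell$. So the added mass is at most $2\mathfrak m+12\mathfrak m\le14K\ell^2$.

By (4.1), the last terms of (4.2) contribute at most $Kr\,(m-\psi(x))^2$ to the quadratic form. We apply Lemma 5, and then Lemma 6 with $a=Kr$, using the coin of $P$. For small $r$ we have $e^{-1/(Kr)}\le p$, as required.

In the resulting network, the knots belonging to $P$ have disappeared, and there is a pin at $x$ if the coin of $P$ shows heads.

**Step 5: the next level.** Treating all the centres defines $\mathcal N_{k+1}$. The coins of level $k$ are independent of $\mathcal N_k$ and of the choice of centres. Hence
$$\mathbb Ef(\mathcal N_k)\ge\mathbb Ef(\mathcal N_{k+1}).$$

We check the hypothesis of Step 2 at level $k+1$.

- The added springs have the required properties, by Steps 3 and 4.
- A new pin lies in a marked cell with heads, so it is active by rule 2.
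- An active knot that belongs to no centre meets only marked cells that are not quiet, so it stays active by rule 2.
- A knot that belongs to a centre has been frozen within distance $2B\ell_k$ of a terminal, or stays active by case (ii), or has been removed.

**Step 6: conclusion.** On $\Omega_0$, every knot of $\mathcal N_0$ is frozen, and so lies within distance $b$ of a single terminal. Thus $\sigma\mapsto(\sigma,\sigma g)$ maps $\mathbb Z$ into $\mathcal N_0$.

Since $|\nabla_eg|\le|e|/b$, the energy of $(1,g)$ is at most $r'$ times the sum of $\mathcal E(g)$ and $b^{-2}$ times the added mass. We conclude by Lemma 5 and the identity $f(\mathbb Z,c\sigma^2)=e^{-c/2}$. ∎

### 4.2. Proof of Lemmas 5 and 6

Assume first that all forms are positive definite. For a closed subgroup $\Gamma_0$, let $Z(x)=\int_{\Gamma_0}e^{-Q(x+y)/2}\,dy$. Theorem 2.1 of [RS] states, for lattices $\Gamma_0$ and all vectors $x,\gamma$, that
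$$Z(x)^2Z(\gamma)^2\le Z(0)^2\,Z(x+\gamma)\,Z(x-\gamma).\tag{4.3}$$
In a suitable basis, any closed subgroup is $\mathbb Z^i\times\mathbb R^j\times\{0\}^l$. Approximating it by $\mathbb Z^i\times(t\mathbb Z)^j\times(t^{-1}\mathbb Z)^l$ extends (4.3) to all closed subgroups.

Let $\Gamma'\subset\Gamma$ be a closed subgroup, and let $h\ge0$ be a bounded even function on $\Gamma$ that is invariant under $\Gamma'$. We claim that
$$\int_{\Gamma\cap\{\sigma=1\}}h\,e^{-Q/2}\ge f(\Gamma',Q)\int_{\Gamma\cap\{\sigma=0\}}h\,e^{-Q/2}.\tag{4.4}$$

If $\sigma$ does not take the value $1$ on $\Gamma'$, the right side is zero. Otherwise choose $\gamma\in\Gamma'$ with $\sigma(\gamma)=1$, and take $\Gamma_0=\Gamma'\cap\{\sigma=0\}$. Integrate first over the cosets of $\Gamma_0$, and use the symmetry $x\mapsto-x$. The two integrals in (4.4) become the integrals of
$$h(x)\,\frac{Z(x+\gamma)+Z(x-\gamma)}2\qquad\text{and}\qquad h(x)Z(x)$$
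over $(\Gamma\cap\{\sigma=0\})/\Gamma_0$. Since $f(\Gamma',Q)=Z(\gamma)/Z(0)$, the claim follows from (4.3) and the inequality between arithmetic and geometric means.

*Proof of Lemma 5.* Let $V'$ be the ambient space of $\Gamma'$, and let $t>0$. Equip $\Gamma\times V'$ with the form $Q(x)+(1+t)Q'(x')-Q(Tx')$. The integral over $V'$ cancels, so this system has the same value of $f$ as $(\Gamma,Q)$.

Apply (4.4) with $h=1$ to the subgroup $\{(Tx',x'):x'\in\Gamma'\}$. This gives $f(\Gamma,Q)\ge f(\Gamma',(1+t)Q')$. Let $t\downarrow0$.

The degenerate case follows by taking limits, since $(Q+t|\cdot|^2)\circ T\le Q'+t\|T\|^2|\cdot|^2$. ∎

*Proof of Lemma 6.* By Poisson summation, the sum over $m$ produces the weight $\vartheta(\lambda(x))$, up to a constant factor, where
$$\vartheta(t)=1+2\sum_{j\ge1}e^{-2\pi^2j^2/a}\cos(2\pi jt).$$
Write $\vartheta=\min\vartheta+h$. For $a\le1$ we have $0\le h\le e^{-1/a}\vartheta\le p\vartheta$.

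The left side of the lemma is thus a convex combination of $f(\Gamma,Q)$ and of the ratio weighted by $h\circ\lambda$, and the latter has coefficient at most $p$. By (4.4), both quantities are at least $f(\Gamma\cap\{\lambda\in\mathbb Z\},Q)$. The inequality follows.

For degenerate $Q$, first add $t|x|^2$ using Lemma 5, and then let $t\downarrow0$. ∎

## 5. Proof of Theorems 2 and 4

### 5.1. Proof of Proposition 7

The event $\Omega_0$ is an intersection of decreasing events. By Lemma 9, their complements have probabilities at most $Cp\le1/2$. These probabilities sum to at most $Cp\mathcal A/b^2$, because there are at most $\mathcal A/b^2$ vertices of positive level.

Harris's inequality [Ha] gives $\mathbb P(\Omega_0)\ge\exp(-Cp\mathcal A/b^2)$.

The exponential in Proposition 10 is also a decreasing function of the seeds and coins. We apply Harris's inequality once more, then Jensen's inequality and Lemma 9. This gives
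$$\mathbb Ef(\mathcal S(F))\ge\exp\Big(-\frac{r'}2\mathcal E(g)-Cp\frac{\mathcal A}{b^2}\Big).$$
Since $p=r^2$, this is the claim. ∎

### 5.2. Proof of Lemma 8

**A surface.** Fix a large integer $n$. Replace each vertex $y$ of $H$, of degree $d_y$, by a rectangle $[0,2d_y+1]\times[0,1]$. Replace each edge by a strip of width $1$ and length $n$. Glue the ends of the strips to the intervals $[2i-1,2i]\times\{1\}$, respecting the orientation and the cyclic order of the edges.

The result is a flat surface $\Sigma$, homeomorphic to a thickening of $H$ in the sphere. It has one boundary component for each face of $H$. Represent the vertex $y$ by the point $c_y=(\frac12,\frac12)$ of its rectangle.

In case (a), distinguish the boundary components corresponding to $u$ and $v$.

In case (b), turn the rectangles of $o$ and $x$ into annuli by gluing their short sides, and distinguish their bottom circles. Represent each terminal leaf by the centre of the unit square adjacent to its strip.

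Represent each edge by the curve that follows the mid-lines of these pieces. It has length at most $n+4\Delta+2$, and each of its points is the centre of a flat disc of radius $1/2$ in $\Sigma$.

**The packing.** We use Koebe's slit mapping theorem (see [MR]). It states that the interior of a planar surface with finitely many non-degenerate boundary components, two of them distinguished, maps conformally onto $(0,L)\times(\mathbb R/\mathbb Z)$ minus finitely many slits. The distinguished components go to the two ends. One may require the slits to be all circular, or all parallel to the axis.

We take circular slits in case (a). In case (b) we take axial slits, with $o$ at the end $0$. Denote the map by $\Phi=U+iU^*$.

Place the vertex $y$ at $\Phi(c_y)$, and put $\rho_y=|\Phi'(c_y)|/8$. By Koebe's one-quarter theorem, the discs of these radii are embedded and disjoint. Hence $\mathcal A\le L$.

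By Koebe's distortion estimate, $|\Phi''/\Phi'|\le8$ along the edge curves. Their images therefore form a $\Lambda$-packing, with $\Lambda$ depending only on $n$ and $\Delta$. The assertion about windings in (a) holds by construction.

**The discrete energy.** Let $h$ be $U$ or a local determination of $U^*$. Its Dirichlet integral over $\Sigma$ equals $L$.

The averages of $h$ over the two ends of a strip differ by at most $\sqrt n\,\|\nabla h\|_{L^2(\text{strip})}$. Also, $h(c_y)$ is the mean of $h$ over a disc. By the Poincaré and trace inequalities, it differs from the average over an adjacent end by at most $C_\Delta\|\nabla h\|_{L^2}$. This last norm is taken on the rectangle of $y$, or on the unit square if $y$ is a terminal leaf. Summing over the edges gives
$$\mathcal E(h)\le(\sqrt n+C_\Delta)^2L.\tag{5.1}$$

**Case (a).** The unit current from $u$ to $v$ defines a closed one-form on $\Sigma$. It vanishes on the rectangles, is constant along each strip, and has energy $R/n$.

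Its period is $\pm1$ on every circle $\{U=t\}$ that avoids the slits. Conformal invariance and the Cauchy–Schwarz inequality on these circles give $R/n\ge L$.

Since $g=U^*$, both bounds now follow from (5.1) when $n$ is large.

**Case (b).** Take the discrete harmonic function equal to $0$ at $o$ and $1$ at $x$. Extend it to be constant on the vertex pieces and affine on the strips. Its Dirichlet integral is $1/(nR)$.

It increases by $1$ along almost every axial line, so $1/(nR)\ge1/L$. Thus
$$L\ge nR\ge n/\Delta.$$

The Poincaré inequality on unit squares shows that $U\le C_0\sqrt L$ on $T_0$ and $U\ge L-C_0\sqrt L$ on $T_1$, with $C_0$ an absolute constant. For a small $\delta>0$, put
$$b=\delta L,\qquad t=b+C_0\sqrt L,\qquad g=0\vee\frac{U-t}{L-2t}\wedge1.$$
We have $t/L\le\delta+C_0\sqrt{\Delta/n}$. So for small $\delta$ and large $n$, the function $g$ meets the requirements of the anchored setting. By (5.1),
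$$\mathcal E(g)\le\frac{(\sqrt n+C_\Delta)^2L}{(L-2t)^2}\le\frac{1+\varepsilon}R,\qquad\frac{\mathcal A}{b^2}\le\frac1{\delta^2R}.\qquad∎$$

### 5.3. Proof of Theorem 2

We may assume $u\ne v$. Fourier expansion gives
$$\langle\cos(\theta_u-\theta_v)\rangle_{G,\beta}=\frac{\sum_{\operatorname{div}j=\delta_u-\delta_v}\prod_eI_{j_e}(\beta)}{\sum_{\operatorname{div}j=0}\prod_eI_{j_e}(\beta)},\tag{5.2}$$
where the sums run over integer flows on $G$, and the $I_j$ are the modified Bessel functions.

We recall the representation of Hartman and Watson [HW], in the form given by Yor [Yo]. Let $Y$ be a planar Brownian motion started at $\sqrt\beta$ and conditioned on $|Y_1|=\sqrt\beta$. Then $\arg Y_1$ has density proportional to $e^{\beta\cos\theta}$. Given $|Y|$, the total angle is a centred Gaussian variable of variance $\tau=\int_0^1|Y_s|^{-2}ds$. Hence
$$I_j(\beta)/I_0(\beta)=\mathbb E\,e^{-j^2\tau/2}.$$

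Given its endpoint, $Y$ is a Brownian bridge. So for every $\delta>0$, it stays within $\delta\sqrt\beta$ of its starting point, except with probability exponentially small in $\beta$. With $r=(1+\varepsilon)/\beta$, it follows that $\mathbb P(\tau>r)\le r^3$ for large $\beta$.

Let $(\tau_e)$ be independent copies of $\tau$. Consider the system of integer flows with $\operatorname{div}j=\sigma(\delta_u-\delta_v)$ and quadratic form $\sum_e\tau_ej_e^2$. Let $f(\tau)$ be its ratio, and $Z_0(\tau)$ the denominator of that ratio. Then (5.2) equals $\mathbb E[Z_0f]/\mathbb E[Z_0]$.

Both $Z_0$ and $f$ are decreasing in each $\tau_e$, the latter by Lemma 5. By Harris's inequality, (5.2) is at least $\mathbb Ef(\tau)$.

Now pack the dual graph as in Lemma 8(a), and let $F=\{e:\tau_e>r\}$. For a suitable orientation, the increments of an integer twisted configuration form an integer flow on $G$ with divergence $\sigma(\delta_u-\delta_v)$. Lemma 5 therefore gives $f(\tau)\ge f(\mathcal S(F))$.

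By Proposition 7, with $R=R_G(u,v)$,
$$\langle\cos(\theta_u-\theta_v)\rangle_{G,\beta}\ge\exp\Big(-(1+\varepsilon)^3\frac R{2\beta}-\frac{CR}{\beta^2}\Big),$$
where $C$ depends only on $\Delta$ and $\varepsilon$. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

### 5.4. Proof of Theorem 4

Loops play no role, and we may assume $x\ne o$. Put $R=R_H(x,o)$ and $q_j=\mathbb P(\phi(x)=j)$.

For the upper bound, we use that a Gaussian sum over a translate of a lattice is at most the sum over the lattice itself, by Poisson summation. Completing the square then gives $\mathbb Ee^{t\phi(x)}\le e^{t^2\beta R/2}$. Hence $\operatorname{Var}\phi(x)\le\beta R$.

For the lower bound, use Lemma 8(b) with $r=1/\beta$ and $F=\emptyset$. Then $f(\mathcal S(\emptyset))=q_1/q_0$. For any $\delta\in(0,1)$ and all large $\beta$, Proposition 7 yields
$$q_1/q_0\ge e^{-c},\qquad c=\frac{1+\delta}{2\beta R}.$$

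Apply (4.3) to the lattice $\{\phi(x)=0\}$, with the vectors $j\gamma$ and $\gamma$, where $\gamma$ is an integer configuration with $\gamma(x)=1$. We obtain
$$q_{j+1}q_{j-1}\ge e^{-2c}q_j^2.$$
So $j\mapsto\log q_j+cj^2$ is convex and even, and hence non-decreasing in $|j|$. It follows that
$$\operatorname{Var}\phi(x)\ge\frac{\sum_jj^2e^{-cj^2}}{\sum_je^{-cj^2}}.$$

Since $R\ge1/\Delta$, we have $c\le\Delta/\beta$. The last ratio is therefore $(1+o(1))/(2c)$ as $\beta\to\infty$, uniformly in $H$ and $x$. Taking $\delta$ small completes the proof. ∎
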